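\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[margin=1.05in]{geometry}
\usepackage{xurl}
\usepackage[hidelinks]{hyperref}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Hyperbolic Kazhdan groups with two relators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that there are infinite hyperbolic groups with Kazhdan's property~(T) defined by two generators and two relators. Thus the least number of relators of an infinite hyperbolic Kazhdan group is two. For any given $R\geq2$, the group can be chosen to fix a point in every isometric action on an $L^r$-space with $2\leq r\leq R$. Up to a finite kernel and finite index, the examples are triangles of Frobenius groups whose links have girth six. Hyperbolicity follows from a linear recurrence over a finite field, which excludes flat planes. The fixed point argument uses cancellation in exponential sums over small multiplicative subgroups.
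\end{abstract}
\maketitle

\section{Introduction}

Let $k$ and $p$ be odd primes with $p\equiv1\pmod k$. Let $\lambda\geq2$ be an integer of multiplicative order $k$ modulo $p$, and let $\mu\geq2$ be an integer not divisible by $k$. We study the two-relator group
\begin{equation}\label{eq:presentation}
G=G(p,\lambda,\mu)=\langle a,t\mid aua^{-1}=u^{\lambda},\ t^3=u^p\rangle,
\qquad\text{where }u=ta^{\mu}t^{-1}a^{-1}.
\end{equation}
Here $u$ abbreviates a word and is not a third generator. We use these groups to determine how few relators an infinite hyperbolic group with Kazhdan's property~(T) can have.

One relator is never enough, since an infinite one-relator group maps onto $\Z$. Upper bounds have come from the search for small presentations of hyperbolic Kazhdan groups. In answer to a question of Dru\c tu, Caprace constructed an example with four generators and sixteen relators \cite{Caprace18}. Caprace, Conder, Kaluba and Witzel then found examples with two generators and five relators \cite[Theorem~1.2]{CCKW22}; this is the smallest count we know in the literature. We prove that, for every sufficiently large prime $k\equiv2\pmod3$, there are $p$, $\lambda$ and $\mu$ such that
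$$
G(p,\lambda,\mu)\quad\text{is infinite, is hyperbolic, and has property (T)}.
$$
The minimum is therefore two, and it is attained by balanced presentations. As $k$ grows, these groups have fixed points on $L^r$-spaces for arbitrarily large $r$. It follows that the conformal dimension of the boundary is unbounded on the class of two-relator hyperbolic groups. None of our examples acts properly on a finite-dimensional CAT(0) cube complex. In contrast, hyperbolic one-relator groups are virtually compact special, according to the recent preprint \cite{OpenAI26}.

Earlier work provides the geometric setting. Lubotzky, Manning and Wilton obtained hyperbolic Kazhdan groups from triangles of finite groups with cyclic edge groups \cite{LMW19}. The five-relator examples of \cite{CCKW22} are extensions of such groups by a rotation of order three, and we use the same rotation. Triangles of Frobenius groups of order $21$ go back to Ronan \cite{Ronan84}; the resulting groups act geometrically on Euclidean buildings and are not hyperbolic. The angle between two complements of a Frobenius group is expressed through Gaussian periods in \cite[\S2.1]{CCKW22}. Barr\'e and Pichot relate Sidon sequences to nonpositive curvature of triangle complexes and reduce the description of their flat planes to a tiling problem \cite{BP23}.

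A Frobenius vertex group needs few relations, but its links contain hexagons, so hyperbolicity cannot be read from the girth. The exponent $\mu$ in \eqref{eq:presentation} twists the identifications of the edge groups. It costs no relator, and we use it twice: to show that a normal cyclic subgroup is finite, and to prevent the hexagons from fitting together into a plane.

In Section~\ref{sec:kernel}, we show that $G$ maps with finite kernel onto an extension $\Gamma\rtimes\Z/3\Z$ of a triangle of Frobenius groups $\Gamma$. Equating two powers to save a relator, at the price of a central extension, is a classical device; see \cite{CR80}. In our situation the common power need not be central, and the first relator shows that it generates a normal subgroup. In Section~\ref{sec:links}, we list all hexagons in the links under an additive hypothesis on the powers of $\lambda$. Section~\ref{sec:flats} solves the resulting tiling problem: $G$ is hyperbolic exactly when $-\mu^3$ is a primitive root modulo $k$.

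The fixed point criterion of Section~\ref{sec:fixed-points} follows the method of angles between averaging projections, due to Dymara and Januszkiewicz \cite{DJ02}, Ershov and Jaikin-Zapirain \cite{EJ10}, and, for Banach spaces, Oppenheim \cite{Oppenheim17}. In Section~\ref{sec:parameters}, Linnik's theorem and the estimate of Bourgain, Glibichuk and Konyagin \cite{BGK06} supply parameters satisfying both criteria. For given parameters the hypotheses can be checked by a finite computation, but we do not exhibit numerical values. The result concerns the number of relators and not their total length. All our examples have torsion.

\section{The presentation and its finite kernel}
\label{sec:kernel}

Throughout, $k,p,\lambda,\mu$ are as in the introduction, and $G$ is the group \eqref{eq:presentation}. We write
$$
S=\{1,\lambda,\ldots,\lambda^{k-1}\}\subseteq\F_p^\times
$$
for the subgroup of order $k$. The index $i$ ranges over $\Z/3\Z$. Define
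\begin{equation}\label{eq:triangle-group}
\Gamma=\langle a_0,a_1,a_2\mid a_i^k=1,\ u_i^p=1,\ a_iu_ia_i^{-1}=u_i^\lambda\text{ for all }i\rangle,
\qquad\text{where }u_i=a_{i+1}^{\mu}a_i^{-1}.
\end{equation}
The cyclic shift of the generators is an automorphism of $\Gamma$. Let $\overline G=\Gamma\rtimes\langle t\rangle$, where $t$ has order three and $ta_it^{-1}=a_{i+1}$. Writing $a=a_0$ and eliminating $a_1,a_2$, we obtain
\begin{equation}\label{eq:extension}
\overline G=\langle a,t\mid t^3=1,\ a^k=1,\ u^p=1,\ aua^{-1}=u^\lambda\rangle,
\end{equation}
with $u$ as in \eqref{eq:presentation}. Thus $\overline G$ is a quotient of $G$. The following proposition shows that the two relators of $G$ recover the four relators of $\overline G$ up to a finite subgroup.

\begin{proposition}\label{prop:finite-kernel}
The kernel of the natural surjection $G\to\overline G$ is finite.
\end{proposition}

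\begin{proof}
In $G$, put $z=t^3=u^p$ and $b=ta^\mu t^{-1}=ua$. The element $z$ commutes with $t$ and $u$, and the first relation gives $aza^{-1}=z^\lambda$. The two expressions for $b$ therefore yield
$$
bzb^{-1}=uz^\lambda u^{-1}=z^\lambda
\qquad\text{and}\qquad
bzb^{-1}=ta^\mu za^{-\mu}t^{-1}=z^{\lambda^\mu}.
$$
Since $\lambda,\mu\geq2$, the integer $\lambda^\mu-\lambda$ is nonzero, and $z$ has finite order. Conjugation by $a$ maps the finite group $\langle z\rangle$ into itself, hence onto itself. Thus $\langle z\rangle$ is a finite normal subgroup of $G$.

We now work in $G/\langle z\rangle$, where $t^3=u^p=1$. The integer $1+\lambda+\cdots+\lambda^{k-1}$ is divisible by $p$, so
$$
b^k=(ua)^k=u^{1+\lambda+\cdots+\lambda^{k-1}}a^k=a^k.
$$
Put $c=a^k$. Since $b^k=tc^\mu t^{-1}$, this identity reads $t^{-1}ct=c^\mu$. Applying it three times gives $c=c^{\mu^3}$, so $c$ has finite order. The finite group $\langle c\rangle$ is centralized by $a$ and normalized by $t$. It is therefore normal in $G/\langle z\rangle$, and the quotient by it has the presentation \eqref{eq:extension}.
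\end{proof}

In particular, $G$ and $\Gamma$ are quasi-isometric. One of them is infinite, or hyperbolic, if and only if the other is.

\section{Vertex groups and their links}
\label{sec:links}

Let $X$ be the group of affine maps $x\mapsto sx+y$ of $\F_p$, with $s\in S$ and $y\in\F_p$. It has order $pk$. Define $\alpha,\beta,\tau\in X$ by
$$
\alpha(x)=\lambda x,\qquad\tau(x)=x+1,\qquad\text{and}\qquad\beta=\tau\alpha\tau^{-1}.
$$
The subgroups $A=\langle\alpha\rangle$ and $B=\langle\beta\rangle$ have order $k$ and are the stabilizers of $0$ and $1$. Hence $A\cap B=1$. Exponents of elements of order $k$ will be taken in $\F_k$.

The element $\gamma=\beta\alpha^{-1}$ is the nontrivial translation by $1-\lambda$, and $X$ has the presentation
$$
X=\langle\alpha,\gamma\mid\alpha^k=1,\ \gamma^p=1,\ \alpha\gamma\alpha^{-1}=\gamma^\lambda\rangle.
$$
Since $\beta^k=1$ and $\mu$ is invertible modulo $k$, the group
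$$
X_i=\langle a_i,a_{i+1}\mid a_i^k=a_{i+1}^k=1,\ u_i^p=1,\ a_iu_ia_i^{-1}=u_i^\lambda\rangle
$$
is identified with $X$ by
\begin{equation}\label{eq:vertex-identification}
a_i\longmapsto\alpha\qquad\text{and}\qquad a_{i+1}\longmapsto\beta^{1/\mu}.
\end{equation}
By \eqref{eq:triangle-group}, $\Gamma$ is the colimit of the triangle of groups with vertex groups $X_i$, edge groups $A_i=\langle a_i\rangle$, and trivial face group. The link at each vertex is the coset graph $\mathcal L$, which has vertex set $X/A\sqcup X/B$ and an edge joining $gA$ to $gB$ for each $g\in X$.

\begin{definition}\label{def:B3}
The set $S$ is a \emph{$B_3$-set} if an equality $s_1+s_2+s_3=s_1'+s_2'+s_3'$ between elements of $S$ holds only when $(s_1',s_2',s_3')$ is a rearrangement of $(s_1,s_2,s_3)$. Repeated elements are allowed.
\end{definition}

Adding $1\in S$ to both sides shows that a $B_3$-set has the same property for sums of fewer than three terms. Under this hypothesis we can list all short relations between $A$ and $B$.

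\begin{lemma}\label{lem:hexagons}
Suppose that $S$ is a $B_3$-set. Let $1\leq n\leq3$ and $d_1,\ldots,d_{2n}\in\F_k^\times$. Then
\begin{equation}\label{eq:alternating-word}
\alpha^{d_1}\beta^{d_2}\cdots\alpha^{d_{2n-1}}\beta^{d_{2n}}=1
\end{equation}
if and only if $n=3$ and
\begin{equation}\label{eq:hexagon}
d_1=d_4,\qquad d_2=d_5,\qquad d_3=d_6,\qquad\text{and}\qquad d_2+d_4+d_6=0.
\end{equation}
In particular, $\mathcal L$ has girth six.
\end{lemma}

\begin{proof}
Put $e_j=d_1+\cdots+d_j\in\F_k$. Substituting $\beta^d=\tau\alpha^d\tau^{-1}$ and using $\alpha^e\tau=\tau^{\lambda^e}\alpha^e$, we find that the left-hand side of \eqref{eq:alternating-word} equals
$$
\tau^{\lambda^{e_1}-\lambda^{e_2}+\cdots+\lambda^{e_{2n-1}}-\lambda^{e_{2n}}}\,\alpha^{e_{2n}}.
$$
By hypothesis, this element is trivial exactly when $e_{2n}=0$ and the $e_j$ with odd index are a rearrangement of those with even index.

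Suppose that these conditions hold, and read the indices modulo $2n$. Consecutive terms $e_j$ are distinct, because every $d_j$ is nonzero. If $n\leq2$, then every even index is adjacent to $1$, so $e_1$ equals no term with even index. This is impossible. If $n=3$, each odd index $j$ is adjacent to every even index except $j+3$. Hence $e_{j+3}=e_j$ for all $j$. It follows that $d_{j+3}=d_j$ and $d_1+d_2+d_3=e_3=e_6=0$, which gives \eqref{eq:hexagon}.

Conversely, \eqref{eq:hexagon} implies that $(e_1,\ldots,e_6)=(e_1,e_2,0,e_1,e_2,0)$, so the word is trivial. Closed paths of length $2n$ without backtracking in $\mathcal L$ correspond to relations \eqref{eq:alternating-word} with nonzero exponents. Since $(1,1,-2,1,1,-2)$ satisfies \eqref{eq:hexagon}, the girth is six.
\end{proof}

We use the theorem of Gersten and Stallings in the following form; see \cite{Stallings91} and \cite[Theorem~II.12.28]{BH99}. Consider a triangle of finite groups with trivial face group, in which each vertex group is generated by its two edge groups and the three coset graphs have girth at least six. Then the vertex groups embed in the colimit. The colimit acts on a CAT(0) complex of unit equilateral triangles, with one triangle as a strict fundamental domain and with the given groups as its stabilizers. The links are the coset graphs.

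Assume that $S$ is a $B_3$-set, and let $Y$ be this complex for $\Gamma$. Denote the fundamental triangle by $\Delta$ and its vertex with stabilizer $X_i$ by $y_i$. The edge $[y_{i-1},y_i]$ has stabilizer $A_i$. We say that the translates of $y_i$ and of $[y_{i-1},y_i]$ have \emph{type} $i$. Every triangle of $Y$ is $g\Delta$ for a unique $g\in\Gamma$, and the triangles containing its edge of type $i$ are
\begin{equation}\label{eq:adjacent-triangles}
ga_i^d\Delta\qquad\text{for }d\in\F_k.
\end{equation}
The complex $Y$ is locally finite, and the action is proper and cocompact.

\begin{corollary}\label{cor:infinite}
If $S$ is a $B_3$-set, then $\Gamma$ is infinite.
\end{corollary}

\begin{proof}
Otherwise $Y$ is a finite contractible complex. Since $k\geq3$ and $|\Gamma|\geq|X|=pk$, counting its cells gives
$$
1=\chi(Y)=|\Gamma|\Bigl(\frac3{pk}-\frac3k+1\Bigr)\geq3,
$$
a contradiction.
\end{proof}

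\section{Flat planes and a hyperbolicity criterion}
\label{sec:flats}

A \emph{flat plane} in $Y$ is an isometrically embedded copy of the Euclidean plane. We encode flat planes by functions with values in $\F_k^\times$.

Let $\omega_1,\omega_2,\omega_3\in\R^2$ be unit vectors with sum zero, and let $\Lambda$ be the lattice they generate. The segments $[v,v+\omega_j]$, for $v\in\Lambda$, are the edges of the regular triangular tiling $\mathcal T$. We direct each such edge from $v$ to $v+\omega_j$. The type of a vertex is its image under the homomorphism $\Lambda\to\Z/3\Z$ sending every $\omega_j$ to $1$, and the type of an edge is that of its terminal vertex. Colour the triangles of $\mathcal T$ black and white so that adjacent triangles have different colours.

\begin{definition}\label{def:labelling}
For $\nu\in\F_k^\times$, a \emph{$\nu$-labelling} is a triple of nowhere vanishing functions $f_1,f_2,f_3:\Lambda\to\F_k$ such that
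\begin{equation}\label{eq:labelling}
f_j(v+\omega_j)=\nu f_j(v)\qquad\text{and}\qquad f_1(v)+f_2(v)+f_3(v)=0
\end{equation}
for all $v\in\Lambda$ and $j=1,2,3$. We regard $f_j(v)$ as the label of the edge $[v,v+\omega_j]$.
\end{definition}

\begin{lemma}\label{lem:flats}
Suppose that $S$ is a $B_3$-set, and put $\nu=-\mu\in\F_k^\times$. Then $Y$ contains a flat plane if and only if there is a $\nu$-labelling.
\end{lemma}

\begin{proof}
We begin with a local calculation. Let $f$ assign an element of $\F_k^\times$ to every edge of $\mathcal T$, and put $f_j(v)=f([v,v+\omega_j])$. To a crossing of an edge $e$ of type $i$, attach the element $a_i^{f(e)}$ if the crossing goes from black to white, and its inverse otherwise.

Around a vertex $v$ of type $i$, three incoming edges of type $i$ alternate with three outgoing edges of type $i+1$. The incoming edge $[v-\omega_j,v]$ is opposite the outgoing edge $[v,v+\omega_j]$. Start in a black triangle at $v$ and go once around $v$, crossing an incoming edge first. Every incoming edge is then crossed from black to white, and every outgoing edge from white to black. Under \eqref{eq:vertex-identification}, the elements attached to the two opposite edges are
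$$
\alpha^{f_j(v-\omega_j)}\qquad\text{and}\qquad\beta^{-f_j(v)/\mu}=\beta^{f_j(v)/\nu}.
$$
The group $X_i$ embeds in $\Gamma$. By Lemma~\ref{lem:hexagons}, the product of the six elements is therefore trivial in $\Gamma$ if and only if $f_j(v)=\nu f_j(v-\omega_j)$ for all $j$ and $f_1(v)+f_2(v)+f_3(v)=0$. Thus the products around all vertices are trivial exactly when $f$ is a $\nu$-labelling.

Now let $F\subseteq Y$ be a flat plane. If $F$ meets the interior of a triangle, the intersection is closed in that interior, and it is open by invariance of domain. Hence $F$ contains the triangle. The one-skeleton of $Y$ meets $F$ in a nowhere dense subset of $F$, so local finiteness shows that $F$ is a union of triangles. These tile $F$ edge to edge, and the types of the vertices of one triangle determine all the others. We may therefore identify $F$ with $\mathcal T$ by a type-preserving isometry.

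Write each triangle $D$ of $F$ as $g_D\Delta$. If a black triangle $D$ and a white triangle $D'$ share an edge $e$ of type $i$, then \eqref{eq:adjacent-triangles} gives
\begin{equation}\label{eq:crossing}
g_{D'}=g_Da_i^{f(e)}
\end{equation}
for a unique $f(e)\in\F_k^\times$. The product around each vertex telescopes to $1$. Hence $f$ is a $\nu$-labelling.

Conversely, let $f$ be a $\nu$-labelling. The products around the vertices are trivial and the plane is simply connected, so there are elements $g_D\in\Gamma$, indexed by the triangles of $\mathcal T$, satisfying \eqref{eq:crossing}. The type-preserving isometries $D\to g_D\Delta$ agree on common faces and define a map $\mathcal T\to Y$. Since the labels are nonzero, adjacent triangles have distinct images. The link of each vertex is thus sent to a closed path of length six without backtracking in $\mathcal L$. In a graph of girth six, such a path is an isometrically embedded cycle. Hence $\mathcal T\to Y$ is locally an isometric embedding. Local geodesics in a CAT(0) space are geodesics, so the image is a flat plane.
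\end{proof}

It remains to decide when \eqref{eq:labelling} has a solution without zeros. The next lemma does so by diagonalizing the translations of $\Lambda$.

\begin{lemma}\label{lem:recurrence}
A $\nu$-labelling exists if and only if $\nu^3$ does not generate $\F_k^\times$.
\end{lemma}

\begin{proof}
Put $N=\langle\nu^3\rangle\leq\F_k^\times$. Define characters $\chi_1,\chi_2,\chi_3:\Lambda\to\F_k^\times$ by
$$
\chi_j(\omega_j)=\nu^{-2}\qquad\text{and}\qquad\chi_j(\omega_l)=\nu\quad\text{for }l\neq j.
$$
These values respect the relation $\omega_1+\omega_2+\omega_3=0$. For any $c_1,c_2,c_3\in\F_k$, the functions
\begin{equation}\label{eq:solutions}
f_1=c_2\chi_2-c_3\chi_3,\qquad f_2=c_3\chi_3-c_1\chi_1,\qquad\text{and}\qquad f_3=c_1\chi_1-c_2\chi_2
\end{equation}
satisfy \eqref{eq:labelling}. For $j\neq l$, the image of $\chi_j/\chi_l$ is $N$. Thus the functions \eqref{eq:solutions} vanish nowhere exactly when $c_1,c_2,c_3$ lie in three distinct orbits of $N$ acting on $\F_k$ by multiplication. Such a triple exists if and only if $N\neq\F_k^\times$.

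Suppose that $N=\F_k^\times$. It suffices to show that every solution of \eqref{eq:labelling} has the form \eqref{eq:solutions}. Since $k$ is odd, $\nu^3\neq1$. Let $T_j$ be the translation operator $(T_jf)(v)=f(v+\omega_j)$. These operators commute, and $T_1T_2T_3=1$. From $f_1=-f_2-f_3$ and $(T_j-\nu)f_j=0$, we obtain
$$
(T_2-\nu)(T_3-\nu)f_1=0.
$$
On the span of the translates of $f_1$, one has $T_1=\nu$ and hence $T_3-\nu=-\nu T_2^{-1}(T_2-\nu^{-2})$. Therefore
$$
(T_2-\nu)(T_2-\nu^{-2})f_1=0.
$$
The two roots are distinct. Thus $f_1$ is the sum of two functions in this span on which $T_2$ acts by $\nu$ and by $\nu^{-2}$, respectively. Since $\omega_1,\omega_2$ generate $\Lambda$, these functions are scalar multiples of $\chi_3$ and $\chi_2$.

By symmetry, each $f_j$ is a linear combination of the two characters $\chi_l$ with $l\neq j$. The three characters are distinct and hence linearly independent. Comparing coefficients in $f_1+f_2+f_3=0$ now gives \eqref{eq:solutions}.
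\end{proof}

\begin{theorem}[Hyperbolicity criterion]\label{thm:hyperbolicity}
Suppose that $S$ is a $B_3$-set. Then $G$ is infinite, and $G$ is hyperbolic if and only if $-\mu^3$ is a primitive root modulo $k$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:finite-kernel}, it suffices to consider $\Gamma$. This group is infinite by Corollary~\ref{cor:infinite} and is quasi-isometric to $Y$. According to the Flat Plane Theorem \cite[Theorem~III.H.1.5]{BH99}, a proper cocompact CAT(0) space is hyperbolic if and only if it contains no flat plane. The assertion follows from Lemmas~\ref{lem:flats} and~\ref{lem:recurrence}.
\end{proof}

\section{A fixed point criterion}
\label{sec:fixed-points}

In this section $S$ need not be a $B_3$-set. Put
\begin{equation}\label{eq:theta}
\theta=\max_{\xi\in\F_p^\times}\ \frac1k\Bigl|\sum_{s\in S}\exp\bigl(2\pi\sqrt{-1}\,\xi s/p\bigr)\Bigr|.
\end{equation}
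Let $2\leq r<\infty$, and let $E$ be a nonempty closed affine subspace of a real space $L^r(\Omega)$. Isometric actions on $E$ are affine by the Mazur--Ulam theorem. If a finite group $H$ acts isometrically on $E$, write
$$
P_Hv=\frac1{|H|}\sum_{h\in H}hv.
$$
The map $P_H$ is a $1$-Lipschitz retraction onto the fixed point set of $H$.

For $r=2$, the next estimate is contained in the calculation of \cite[\S2.1]{CCKW22}. We pass to larger $r$ by interpolation and transference; compare \cite{CW77,Oppenheim17}.

\begin{lemma}\label{lem:angle}
Put $\varepsilon=2\theta^{2/r}$. For every isometric action of $X$ on $E$ and every $v\in E$,
$$
\|P_AP_Bv-P_Xv\|\leq\varepsilon\|v-P_Xv\|
\qquad\text{and}\qquad
\|P_BP_Av-P_Xv\|\leq\varepsilon\|v-P_Xv\|.
$$
\end{lemma}

\begin{proof}
Take $P_Xv$ as the origin. The action is then a linear isometric representation $\rho$ on a closed subspace of $L^r(\Omega)$. For $H\leq X$, let $e_H\in\R[X]$ be the average of the elements of $H$. Put $U=\langle\tau\rangle$ and
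$$
\sigma_\pm=\frac1k\sum_{s\in S}\tau^{\pm s}-e_U.
$$
We have $e_X=e_Ue_A$, $e_B=\tau e_A\tau^{-1}$, and $e_A\tau^{\pm1}e_A=(\sigma_\pm+e_U)e_A$. Hence
$$
e_Ae_B-e_X=\sigma_+e_A\tau^{-1}\qquad\text{and}\qquad e_Be_A-e_X=\tau\sigma_-e_A.
$$
It therefore suffices to prove that $\|\rho(\sigma_\pm)\|\leq\varepsilon$.

Write $\sigma_\pm=\sum_{y\in\F_p}m(y)\tau^y$, and define an operator on functions $\phi:\F_p\to\mathbb C$ by $(M\phi)(x)=\sum_ym(y)\phi(x+y)$. It annihilates the constants, and its other Fourier multipliers have modulus at most $\theta$. Thus its norm is at most $\theta$ on $\ell^2$, and it is at most $2$ on $\ell^\infty$. By the Riesz--Thorin theorem, its norm on $\ell^r$ is at most $\varepsilon$.

For a vector $w$, put $w_x=\rho(\tau^x)w$. Since each $\rho(\tau^x)$ is an isometry,
$$
p\,\|\rho(\sigma_\pm)w\|^r
=\int_\Omega\sum_{x\in\F_p}\Bigl|\sum_{y\in\F_p}m(y)w_{x+y}\Bigr|^r
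\leq\varepsilon^r\int_\Omega\sum_{x\in\F_p}|w_x|^r
=p\,\varepsilon^r\|w\|^r.
$$
This proves the lemma.
\end{proof}

\begin{theorem}[Fixed point criterion]\label{thm:fixed-point}
If $2\leq r<\infty$ and $\theta\leq10^{-r}$, then every isometric action of $G$ on a real $L^r$-space has a fixed point.
\end{theorem}

\begin{proof}
Let $E$ be the fixed point set of the kernel of $G\to\overline G$. This kernel is finite by Proposition~\ref{prop:finite-kernel}, so $E$ is a nonempty closed affine subspace on which $\overline G$ acts. A point of $E$ fixed by $\Gamma$ has a finite $\overline G$-orbit, and the barycentre of that orbit is fixed by $G$. It thus suffices to find a fixed point for $\Gamma$.

Write $P_i=P_{A_i}$ and
$$
\delta(v)=\max_i\|v-P_iv\|\qquad\text{for }v\in E.
$$
The function $\delta$ is $2$-Lipschitz, so $\delta(P_iv)\leq3\delta(v)$. Its zeros are the fixed points of $\Gamma$. By hypothesis, the constant of Lemma~\ref{lem:angle} satisfies $\varepsilon\leq1/50$.

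For $i\neq j$, let $Q$ be the average over the vertex group $\langle A_i,A_j\rangle\cong X$. Since $\|v-P_iP_jv\|\leq2\delta(v)$, Lemma~\ref{lem:angle} gives $\|v-Qv\|\leq2\delta(v)+\varepsilon\|v-Qv\|$. Applying the lemma in both orders, we obtain
\begin{equation}\label{eq:almost-commute}
\|P_iP_jv-P_jP_iv\|\leq2\varepsilon\|v-Qv\|\leq\eta\,\delta(v),
\qquad\text{where }\eta=\frac{4\varepsilon}{1-\varepsilon}\leq\frac4{49}.
\end{equation}

Put $\Phi=P_0P_1P_2$. The point $\Phi v$ is fixed by $P_0$. By \eqref{eq:almost-commute},
$$
\begin{aligned}
\|\Phi v-P_1P_0P_2v\|&\leq\eta\,\delta(P_2v)\leq3\eta\,\delta(v),\\
\|\Phi v-P_2P_0P_1v\|&\leq\|P_1P_2v-P_2P_1v\|+\eta\,\delta(P_1v)\leq4\eta\,\delta(v).
\end{aligned}
$$
Thus, for each $i$, there is a point $w$ fixed by $P_i$ within distance $4\eta\,\delta(v)$ of $\Phi v$. For such a point, $\|\Phi v-P_i\Phi v\|\leq2\|\Phi v-w\|$. Therefore
$$
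\delta(\Phi v)\leq8\eta\,\delta(v)\leq\tfrac23\delta(v).
$$
Since also $\|\Phi v-v\|\leq3\delta(v)$, the sequence $(\Phi^nv)$ is Cauchy. Its limit is a zero of $\delta$.
\end{proof}

\begin{remark}\label{rem:one-half}
For property~(T) alone, it is enough that $\theta<1/2$. Indeed, $\theta$ is the cosine of the representation angle between $A$ and $B$ by \cite[\S2.1]{CCKW22}, and the criterion of Ershov and Jaikin-Zapirain \cite[Theorem~5.9]{EJ10} applies to $\Gamma$ when $3\theta^2+2\theta^3<1$. We do not use this sharper constant below.
\end{remark}

\section{The minimal number of relators}
\label{sec:parameters}

The two criteria place opposite demands on $S$. The $B_3$ condition requires $S$ to be small compared with $p$, whereas cancellation in \eqref{eq:theta} requires it not to be too small. Both can be met with $p$ bounded by a fixed power of $k$.

We use two results from number theory. By Linnik's theorem \cite[Chapter~18]{IK04}, there is an absolute constant $L$ such that, for every $q\geq2$, each invertible residue class modulo $q$ contains a prime not exceeding $q^L$. By the theorem of Bourgain, Glibichuk and Konyagin \cite{BGK06}, for every $\kappa>0$ there are constants $C,\epsilon>0$ such that
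\begin{equation}\label{eq:BGK}
\Bigl|\sum_{h\in H}\exp\bigl(2\pi\sqrt{-1}\,\xi h/p\bigr)\Bigr|\leq C|H|p^{-\epsilon}
\end{equation}
for all primes $p$, all subgroups $H\leq\F_p^\times$ with $|H|\geq p^\kappa$, and all $\xi\in\F_p^\times$; see also \cite[Theorem~1.1]{Kowalski24}. The primes at which the $B_3$ condition fails are counted by the usual argument with cyclotomic norms; compare \cite{KS99}.

\begin{lemma}\label{lem:primes}
For every prime $k\geq5$, there is a prime $p\equiv1\pmod k$ with $p\leq k^{8L}$ such that the subgroup $S\leq\F_p^\times$ of order $k$ is a $B_3$-set. For any such choice of $p$, the quantity $\theta$ in \eqref{eq:theta} tends to zero as $k\to\infty$.
\end{lemma}

\begin{proof}
Suppose that $p\equiv1\pmod k$ and that $S=\langle\lambda\rangle$ is not a $B_3$-set. Then $\lambda$ is a root modulo $p$ of a nonzero polynomial
$$
f(x)=x^{n_1}+x^{n_2}+x^{n_3}-x^{n_4}-x^{n_5}-x^{n_6}\in\Z[x],
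\qquad\text{with }0\leq n_j<k.
$$
There are at most $k^6$ such polynomials. The irreducible polynomial $\Psi=1+x+\cdots+x^{k-1}$ does not divide $f$. Otherwise $f$ would be a nonzero constant multiple of $\Psi$, whereas $f(1)=0$. Hence
$$
n(f)=\prod_{\Psi(\zeta)=0}f(\zeta)
$$
is a nonzero integer, and $|n(f)|\leq6^{k-1}$. This integer is the resultant of $\Psi$ and $f$. It is divisible by $p$, since the two polynomials have the common root $\lambda$ modulo $p$. Each $n(f)$ has fewer than $k$ prime divisors greater than $6$. Thus the $B_3$ condition fails for fewer than $k^7$ primes $p\equiv1\pmod k$.

Apply Linnik's theorem to the classes $1+jk$ modulo $k^8$, for $0\leq j<k^7$. It gives $k^7$ distinct primes $p\equiv1\pmod k$ not exceeding $k^{8L}$. For at least one of them, $S$ is a $B_3$-set. Finally, $|S|=k\geq p^{1/(8L)}$. By \eqref{eq:BGK} with $\kappa=1/(8L)$, we have $\theta\leq Cp^{-\epsilon}\leq Ck^{-\epsilon}$, with $C$ and $\epsilon$ independent of $k$.
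\end{proof}

\begin{theorem}\label{thm:main}
Let $R\geq2$. For every sufficiently large prime $k\equiv2\pmod3$, there are parameters $p,\lambda,\mu$ such that the group
$$
G=\langle a,t\mid aua^{-1}=u^\lambda,\ t^3=u^p\rangle,
\qquad\text{where }u=ta^\mu t^{-1}a^{-1},
$$
is infinite, is hyperbolic, and has property~\textup{(T)}. Moreover, every isometric action of $G$ on a real $L^r$-space with $2\leq r\leq R$ has a fixed point.
\end{theorem}

\begin{proof}
For $k$ sufficiently large, Lemma~\ref{lem:primes} provides a prime $p\equiv1\pmod k$ for which $S$ is a $B_3$-set and $\theta\leq10^{-R}$. Choose $\lambda\geq2$ representing a generator of $S$, and choose $\mu\geq2$ such that $-\mu$ is a primitive root modulo $k$. Since $3$ does not divide $k-1$, the residue $-\mu^3$ is also a primitive root. By Theorem~\ref{thm:hyperbolicity}, $G$ is infinite and hyperbolic.

Theorem~\ref{thm:fixed-point} gives the fixed point assertion. In particular, every isometric action of $G$ on a real Hilbert space has a fixed point. For a countable group this is equivalent to property~(T), by the Delorme--Guichardet theorem \cite[Theorem~2.12.4]{BHV08}.
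\end{proof}

\begin{corollary}\label{cor:minimum}
The least number of relators in a presentation of an infinite hyperbolic group with property~\textup{(T)} is two.
\end{corollary}

\begin{proof}
There are infinitely many primes $k\equiv2\pmod3$, so Theorem~\ref{thm:main} gives examples with two relators. A presentation with at most one relator defines a cyclic group if it has at most one generator, and a group mapping onto $\Z$ otherwise. An infinite group with such a presentation therefore maps onto $\Z$ and does not have property~(T).
\end{proof}

\begin{corollary}\label{cor:conformal}
There are infinite hyperbolic Kazhdan groups with two generators and two relators whose boundaries have arbitrarily large Ahlfors regular conformal dimension. They fall into infinitely many quasi-isometry classes, and none acts properly on a finite-dimensional \textup{CAT(0)} cube complex.
\end{corollary}

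\begin{proof}
An infinite hyperbolic Kazhdan group is non-elementary. By a theorem of Bourdon \cite{Bourdon16}, a non-elementary hyperbolic group has a proper isometric action on an $\ell^r$-space whenever $r$ exceeds both $1$ and the Ahlfors regular conformal dimension of its boundary. For the group of Theorem~\ref{thm:main}, this dimension is therefore at least $R$. It is finite and invariant under quasi-isometry, so infinitely many classes occur. The last assertion follows from the theorem of Niblo and Reeves \cite{NR97} that a Kazhdan group acting on a finite-dimensional CAT(0) cube complex fixes a point.
\end{proof}

\end{document}
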